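\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\E}{\mathbb E}
\newcommand{\Pbb}{\mathbb P}
\newcommand{\RGG}{\mathbb P_{\mathrm{RGG}}}
\newcommand{\PER}{\mathbb P_{\mathrm{ER}}}
\newcommand{\tP}{\widetilde{\mathbb P}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\kl}{\operatorname{kl}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\sP}{\mathsf P}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sW}{\mathsf W}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

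\title{Random geometric graphs below the detection threshold:\\ an infinite hierarchy of sharp thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The random geometric graph with $n$ uniform points on $\mathbb S^{d-1}$ and edge density $p$ can be told apart from $G(n,p)$ once $d\ll(npL)^3$, where $L=\log(1/p)$. We describe its law below this threshold, down to $d=np\operatorname{polylog}(n)$, which is within polylogarithmic factors of the dimension at which the latent points become recoverable. Call a random graph $K$-local if it is generated pair by pair, each edge probability being a polynomial in the earlier edges whose monomials span at most $K$ vertices together with the current pair. We prove that the geometric graph is within Kullback--Leibler divergence $O_K((npL)^{K+1}/d^{K-1})$ of a $K$-local graph, and that for $p\to0$ no $K$-local graph does better. This gives infinitely many sharp thresholds $d\asymp(npL)^{(K+1)/(K-1)}$. The first is the detection threshold. Above the second, geometry is indistinguishable from triadic closure. We also show that for $d\ge n^{1+\delta}p$ the log-likelihood is a linear combination of boundedly many subgraph counts, up to an error $n^{-10}$.

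The proof rests on an exact recurrence for the Hoeffding components of an arbitrary function of the graph. It shows that posterior means are low-degree polynomials to every order of accuracy.
\end{abstract}

\tableofcontents

\section{Introduction}

Most of the theory of high-dimensional random geometric graphs (RGGs) asks when the latent geometry leaves no trace in the graph~\cite{DGLU,BDER,BBN,LMSY}. For a wide range of dimensions, however, the geometry is detectable although the latent points cannot be estimated. In that range the graph is not Erd\H{o}s--R\'enyi, and it does not reveal an embedding. This paper identifies its distribution there.

Let $x_1,\dots,x_n$ be independent uniform points of $\mathbb S^{d-1}$, and let $A_{ab}=\one\{\ip{x_a}{x_b}\ge\tau\}$, with $\tau$ chosen so that $\E A_{ab}=p$. Denote the law of this graph by $\RGG$ and the law of $G(n,p)$ by $\PER$, and put $L=\log(1/p)$.

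The two ends of the range are fairly well understood. For constant $p$, Bubeck, Ding, Eldan, and R\'acz~\cite{BDER} located the detection threshold at $d\asymp n^3$. Liu, Mohanty, Schramm, and Yang~\cite{LMSY} showed that signed triangles succeed for $d\ll(npL)^3$, and conjectured that nothing succeeds for $d\gg(npL)^3$. This was proved for $p\ge n^{-1/5}\operatorname{polylog}(n)$ by Hunter, Milojevi\'c, and Sudakov~\cite{HMS}, and by Du, Mao, Sun, Wu, and Xu first for $p\gtrsim n^{-2/3}/\log n$~\cite{DMSWXa} and then for $n^{-1+\delta}\le p=o(1)$~\cite{DMSWXb}. The last paper is our starting point. At the other end, the latent inner products cannot be recovered when $d\gtrsim npL$~\cite{MZ}, while for small $p$ a spectral method recovers them when $L\ll d\ll npL/\log n$~\cite{FZ}.

Less is known in between. Bangachev and Bresler bounded the Fourier coefficients of $\RGG$~\cite{BBa} and sandwiched the graph between two Erd\H{o}s--R\'enyi graphs~\cite{BBb}. The work~\cite{HMS} gives upper bounds on the probabilities of individual graphs, with correction terms given by signed subgraph counts. Mao and Wee~\cite{MW} identified the log-likelihood ratio for constant $p$ and $d\asymp n^3$. To our knowledge, no approximation of $\RGG$ with vanishing total variation error has been available for $d\ll(npL)^3$. For $n\times n$ Wishart matrices, Ch\'etelat and Wells~\cite{CW} found a sequence of approximations, valid for $d\gg n^3$, $d\gg n^2$, $d\gg n^{5/3}$, and so on. Their analysis starts from the Wishart density, which does not exist for $d<n$.

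We show that the graph has such a hierarchy, with $npL$ in the role of $n$. A law $\tP$ on graphs is called \emph{$K$-local} if it can be generated as follows. The pairs of vertices are visited in a fixed order. The pair $e$ becomes an edge with probability $f_e$, truncated to a fixed interval that contains $[p/2,3p/2]$ and lies in $[0,1]$. Here $f_e$ is a polynomial in the earlier entries of $A$, and each of its monomials involves at most $K$ vertices, counting the two endpoints of $e$. Such a model has no latent variables, and its likelihood can be evaluated from its coefficients in $n^{O(K)}$ operations. The $2$-local laws have independent edges. Throughout the paper we assume
\begin{equation}\label{eq:regime}
 1/n\le p\le 1/2,\qquad d\ge np\,(\log n)^{101},
\end{equation}
and we write
\[
 \Gamma_K=\frac{(npL)^{K+1}}{d^{K-1}}.
\]

\begin{theorem}\label{thm:main}
Assume \eqref{eq:regime}.
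\begin{enumerate}
\item[(a)] There is an absolute constant $C$ such that for all large $n$, all $2\le K\le\log n$, and every order of the pairs, some $K$-local law $\tP$ satisfies
\[
 \KL(\RGG\Vert\tP)\le (CK^3)^{K-1}\,\Gamma_K .
\]
For $K=2$ this law is $\PER$.
\item[(b)] For each fixed $K\ge2$ there are $c_K,p_K>0$ such that, if $p\le p_K$ and $n$ is large, every $K$-local law $\tP$ satisfies
\[
 \KL(\RGG\Vert\tP)\ge c_K\Gamma_K,\qquad \TV(\RGG,\tP)\ge c_K\min\{\Gamma_K,1\}.
\]
\end{enumerate}
\end{theorem}

Thus, under \eqref{eq:regime} and for $p\to0$, the RGG is indistinguishable from some $K$-local graph if and only if
\[
 d\gg (np\log(1/p))^{\frac{K+1}{K-1}}.
\]
The case $K=2$ contains the main theorem of~\cite{DMSWXb}. The exponents $3,2,\frac53,\frac32,\dots$ decrease to $1$, the exponent for recovery. Moreover, every RGG satisfying \eqref{eq:regime} is covered by some level. Put
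\[
 \omega=\Big\lceil \frac{\log n}{\log(d/np)}\Big\rceil .
\]
Then part (a) with $K=26\omega+1$ gives a divergence of at most $n^{-11}$.

At $K=3$ the model is a triadic closure process with a single parameter. Let $\phi$ and $\Phi$ be the standard Gaussian density and distribution function.

\begin{theorem}\label{thm:triadic}
Assume \eqref{eq:regime}, and let $\gamma=(\E[A_{12}A_{13}A_{23}]-p^3)/(p(1-p))^2$. For any order of the pairs, let $\tP$ be the law given by
\[
 f_{ab}=p+\gamma\sum_{w:\ aw,\,bw\text{ precede }ab}(A_{aw}-p)(A_{bw}-p),
\]
truncated to $[p/2,3p/2]$. Then $\KL(\RGG\Vert\tP)=O((npL)^4/d^2)$. Moreover, throughout \eqref{eq:regime},
\[
 \KL(\RGG\Vert\PER)=(1+o(1))\,\frac{n^3}{12d}\bigg(\frac{\phi(\Phi^{-1}(p))^2}{p(1-p)}\bigg)^3 .
\]
\end{theorem}

So for $(npL)^2\ll d\ll(npL)^3$, a test that rejects $G(n,p)$ gives no evidence of geometry as opposed to triadic closure. Our last theorem shows that, on its typical set, the RGG has the form of an exponential random graph. Let $N_H(G)$ be the number of copies of $H$ in $G$.

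\begin{theorem}\label{thm:loglik}
Assume \eqref{eq:regime} and let $n$ be large. There are real numbers $\beta_H=\beta_H(n,p,d)$, indexed by the graphs $H$ with at most $C\omega^2$ vertices, such that
\[
 \E_{G\sim\RGG}\Big|\log\frac{\RGG(G)}{\PER(G)}-\sum_H\beta_HN_H(G)\Big|\le n^{-10}.
\]
If $d\ge n^{1+\delta}p$, the number of terms is bounded in terms of $\delta$ alone.
\end{theorem}

We have not tried to optimize the exponent $101$ or the bound $C\omega^2$. The converse in Theorem~\ref{thm:main}(b) is proved only for small $p$. It keeps the total variation distance away from $0$, but does not show that it tends to $1$.

\paragraph{Proof strategy.}
By the chain rule, it suffices to approximate the posterior probability of one edge given the earlier ones. The reduction of such problems to posterior estimates comes from~\cite{BBN,LMSY,MWX,DMSWXa}, and the idea of a recurrence that passes to larger sets of vertices comes from~\cite{DMSWXb}. The cavity recurrence of~\cite{DMSWXb} bounds posterior moments, and it uses that the neighborhood of a vertex is nearly a product measure. We need to compute posterior means to all orders, including in regimes where that fails.

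We therefore argue by duality, and study an arbitrary function $R$ of the graph. As a function of the latent points, $R$ is constant except for jumps across the walls $\ip{x_a}{x_w}=\tau$. This gives an exact linear identity: away from the walls, the gradient of the Hoeffding component of $R$ on a set $V$ is a sum of jumps of its components on the sets $V\cup\{w\}$. Each use of the identity gains a factor $\sqrt{npL/d}$. Hence each component of $R$ is close to a component of a polynomial in $A$. If $R$ is orthogonal to all polynomials on $K$ vertices, its low components must then be very small, and so $R$ cannot help to predict an edge.

\paragraph{Organization.}
Section~\ref{sec:main} deduces Theorem~\ref{thm:main}(a) from a theorem on posterior means. Section~\ref{sec:rec} derives the recurrence and Section~\ref{sec:close} closes it. Section~\ref{sec:cons} proves Theorems~\ref{thm:triadic} and~\ref{thm:loglik}, and Section~\ref{sec:lower} proves Theorem~\ref{thm:main}(b). Section~\ref{sec:flat} contains a concentration estimate used throughout.

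\paragraph{Notation.}
We take $n$ large and set
\[
 \Lambda=\log(nd),\qquad B=\Lambda^5,\qquad \lambda=npL/d .
\]
Then \eqref{eq:regime} gives $d\ge np\Lambda^{100}$ and $e^{-\Lambda}\le\lambda\le\Lambda^{-99}$. Also $\Gamma_K=n^2(pL)^2\lambda^{K-1}$. Let $\xi_{ab}=\sqrt d\,\ip{x_a}{x_b}$, let $\varphi$ be its density, and let $t=\sqrt d\,\tau$. Each $\xi_{ab}$ is subgaussian with variance proxy $1$, and the variables indexed by the edges of a forest are independent. Put
\[
 \psi_f=\frac{A_f-p}{\sqrt{p(1-p)}},\qquad \psi_S=\prod_{f\in S}\psi_f .
\]
We write $\|\cdot\|$ for the $L^2$ norm over the latent points and $\E_w$ for integration over $x_w$. The constants $c,C$ are absolute unless stated otherwise.

\section{Proof of Theorem~\ref{thm:main}(a)}\label{sec:main}

The argument has four parts.
\begin{enumerate}
\item The chain rule bounds the divergence by the sum of the squared errors made in predicting each edge.
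\item The error of the best polynomial predictor is a function $R$ of the graph that is orthogonal to all polynomials on $K$ vertices.
\item The gradients of the Hoeffding components of any function of the graph satisfy a contracting recurrence.
\item The recurrence and the orthogonality make the low components of $R$ geometrically small, and this bounds $\|R\|$.
\end{enumerate}

\subsection{Reduction to predicting one edge}

For a pair $e$ and a set $M$ of other pairs, define
\[
 q_e=\Pbb(A_e=1\mid A_M),\qquad m_e=\E[\psi_e\mid A_M]=\frac{q_e-p}{\sqrt{p(1-p)}} .
\]
When an order of the pairs is given, $M$ is the set of pairs preceding $e$. The following estimate is proved in Section~\ref{sec:flat}.

\begin{proposition}[conditional edge probabilities]\label{prop:flat}
Let $\eta=\Lambda^{11}\sqrt{np/d}\le\Lambda^{-39}$. For all $e$ and $M$,
\[
 \Pbb(|q_e-p|>\eta p)\le e^{-\Lambda^7}.
\]
\end{proposition}

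\begin{lemma}[chain rule]\label{lem:chain}
Let $g_e$ be a function of the pairs preceding $e$. Let $\tP$ be the law whose conditional edge probabilities are $p+\sqrt{p(1-p)}\,g_e$, truncated to $[p/2,3p/2]$. Then
\[
 \KL(\RGG\Vert\tP)\le 8\sum_e\|m_e-g_e\|^2+e^{-\Lambda^6}.
\]
\end{lemma}

\begin{proof}
Let $\tilde q_e$ be the truncated probability and $\kl$ the divergence between Bernoulli laws. The left side equals $\sum_e\E\kl(q_e\Vert\tilde q_e)$, and
\[
 \kl(q_e\Vert\tilde q_e)\le\frac{(q_e-\tilde q_e)^2}{\tilde q_e(1-\tilde q_e)}\le\frac{8(q_e-\tilde q_e)^2}{p}.
\]
When $q_e\in[p/2,3p/2]$, truncation can only decrease the distance to $q_e$. The opposite case has probability at most $e^{-\Lambda^7}$.
\end{proof}

\subsection{Polynomial approximation of posterior means}

Fix $e=\{1,2\}$ and a set $M$ of pairs with $e\notin M$. From here through Section~\ref{sec:close}, $U$ and $V$ denote vertex sets containing $e$, and $M[V]$ is the set of pairs of $M$ inside $V$. We use the Hoeffding decomposition~\cite{Hoeffding} in the variables $x_3,\dots,x_n$. For a function $F$ of the latent points, put $\bar F_U=\E[F\mid x_U]$ and
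\[
 F_V=\sum_{e\subseteq U\subseteq V}(-1)^{|V\setminus U|}\bar F_U=\prod_{v\in V\setminus e}(1-\E_v)\,\bar F_V,
 \qquad \sP_kF=\sum_{|V|=k}F_V .
\]
The maps $F\mapsto F_V$ are mutually orthogonal projections that sum to the identity. Write $\sP_{\le k}=\sP_2+\dots+\sP_k$.

Let $\cG$ be the space of functions of $A_M$. Let $\cG_k\subseteq\cG$ be the span of the functions of $A_{M[V]}$ with $|V|\le k$, and let $\Pi_k$ be the orthogonal projection onto $\cG_k$. The elements of $\cG_K$ are exactly the polynomials allowed in a $K$-local law, and they are fixed by $\sP_{\le K}$.

\begin{theorem}\label{thm:post}
There is an absolute constant $C_*$ with the following property. Let $2\le k\le K\le\Lambda^2$ and $\rho=C_*K^{3/2}\sqrt\lambda$. Every bounded $F$ with $\sP_{\le k}F=F$ satisfies
\begin{equation}\label{eq:postF}
 \big\|\E[F\mid A_M]-\Pi_KF\big\|\le\rho^{K+1-k}\|F\|+e^{-\Lambda^7/3}\|F\|_\infty .
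\end{equation}
For $F=\psi_e$ we have the sharper bound
\begin{equation}\label{eq:poste}
 \|m_e-\Pi_K\psi_e\|\le C\,pL\,\rho^{K-1}.
\end{equation}
\end{theorem}

In words, the best polynomial estimator approaches the Bayes estimator geometrically fast in the number of vertices it uses. The proof is completed in Section~\ref{sec:close}.

\subsection{Proof of the upper bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Apply Lemma~\ref{lem:chain} with $g_e=\Pi_K\psi_e$. The resulting law is $K$-local. By \eqref{eq:poste}, its divergence from $\RGG$ is at most
\[
 Cn^2(pL)^2(C_*^2K^3\lambda)^{K-1}+e^{-\Lambda^6}\le(CK^3)^{K-1}\Gamma_K ,
\]
where we used $\Gamma_K\ge e^{-K\Lambda}$. For $K=2$, the space $\cG_2$ consists of constants, so $g_e=0$ and the law is $\PER$.
\end{proof}

\section{Derivation of the gradient recurrence}\label{sec:rec}

Fix $R\in\cG$. We regard $R$ as a function on $\{0,1\}^M$ that vanishes on patterns of probability zero, so that $|R|\le\|R\|_\infty$ everywhere.

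\subsection{Step 1: Gaussian comparison on few vertices}

Let $Q_V$ be the cube on which $|\xi_f|\le B$ for all pairs $f$ in $V$. Its complement has probability at most $|V|^2e^{-B^2/2}$.

\begin{lemma}[Gaussian comparison]\label{lem:gauss}
Let $2\le k=|V|\le\Lambda^8+1$. On $Q_V$, the joint density of the $\xi_f$, divided by the standard Gaussian density, equals
\[
 1+\frac1{\sqrt d}\sum_{\{a,b,c\}\subseteq V}\xi_{ab}\xi_{bc}\xi_{ac}+O\Big(\frac{(kB)^6}{d}\Big)=1+O(\Lambda^{-11}).
\]
Moreover, $0\le t\le C\sqrt L$, and $\varphi(u)\asymp\phi(u)\asymp p\sqrt L$ for $|u-t|\le L^{-1/2}$.
\end{lemma}

\begin{proof}
Write the Gram matrix of $x_V$ as $I+\Xi/\sqrt d$. Its density is proportional to $\det(I+\Xi/\sqrt d)^{(d-k-1)/2}$ \cite[Section~5.1]{Muirhead}. On the cube, $|\tr\Xi^j|\le(kB)^j$ for $j\ge2$, so the logarithm of this expression is
\[
 -\tfrac14\tr\Xi^2+\tfrac1{6\sqrt d}\tr\Xi^3+O((kB)^4/d).
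\]
The cubic term is odd, and both laws give the cube mass $1-O(1/d)$. This determines the normalizing constant and proves the expansion. The case $k=2$ gives $1-\Phi(t)=(1+o(1))p$. Hence $1+t\asymp\sqrt L$ and $\phi(t)\asymp(1+t)p$, and the last assertion follows.
\end{proof}

Taking ratios, we get the same comparison for conditional densities, given either the Gram matrix of a subset or the coordinates indexed by a forest.

\subsection{Step 2: differentiating the Hoeffding components}

Call a rotation-invariant function $F(x_V)$ \emph{cellwise Lipschitz} if $F=F^\alpha$ on $\{A_{M[V]}=\alpha\}$ for Lipschitz functions $F^\alpha$. For such $F$ we let $\|F\|_\infty$ be the supremum of all $|F^\alpha|$, and we use three operations.
\begin{itemize}
\item $\nabla_aF$ is $d^{-1/2}$ times the spherical gradient of $F^\alpha$ in $x_a$, with $\alpha$ held fixed. Thus $\nabla_a\xi_{aw}=x_w^\perp$, the projection of $x_w$ orthogonal to $x_a$.
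\item $\sJ_{aw}F$ is the jump of $F$ across the wall $\xi_{aw}=t$. It is the change in $F^\alpha$ when $\alpha_{aw}$ goes from $0$ to $1$. It is zero if $aw\notin M[V]$.
\item For $w\notin e$, the \emph{wall term} is
\[
 \sW_{aw}F=\varphi(t)\,\E_w\big[(\sJ_{aw}F)\,x_w^\perp\,\big|\,\xi_{aw}=t\big].
\]
It is a vector-valued function of $x_{V\setminus w}$.
\end{itemize}

\begin{lemma}[gradient identity]\label{lem:identity}
Each $R_V$ is cellwise Lipschitz, with $\|R_V\|_\infty\le2^{|V|}\|R\|_\infty$. For $a\in V$, almost everywhere,
\begin{equation}\label{eq:identity}
 \nabla_aR_V=\sum_{w\notin V}\sW_{aw}R_{V\cup w}-\sum_{w\in V\setminus(e\cup a)}\sW_{aw}R_V .
\end{equation}
\end{lemma}

\begin{proof}
Let $a\in U$, and freeze the entries $A_{M[U]}$. Then $R$ depends on $x_a$ only through the indicators $A_{aw}$ with $w\notin U$. For almost every choice of the other points, its distributional gradient in $x_a$ is
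\[
 \sum_{w\notin U}(\sJ_{aw}R)\,\delta(\xi_{aw}-t)\,x_w^\perp .
\]
Integrating over the points outside $U$ gives
\[
 \nabla_a\bar R_U=\sum_{w\notin U}\sW_{aw}\bar R_{U\cup w}.
\]
The right side is bounded, so $\bar R_U$ is cellwise Lipschitz. Multiply by $(-1)^{|V\setminus U|}$ and sum over $e\cup a\subseteq U\subseteq V$. For $w\notin V$, the terms add up to $\sW_{aw}R_{V\cup w}$. For $w\in V\setminus(e\cup a)$, only the sets $U\subseteq V\setminus w$ occur, and $|V\setminus U|=|V\setminus(U\cup w)|+1$. These terms add up to $-\sW_{aw}R_V$.
\end{proof}

\subsection{Step 3: bounding a wall term}

On $Q_V$, a cellwise Lipschitz $F$ is a function of the coordinates $\xi_f$. Let $\partial_fF$ be its partial derivatives inside the cells. For $|\xi|\le B$, let $\|F\|_\xi^2$ be the integral of $F^2$ over the slice $Q_V\cap\{\xi_e=\xi\}$, against the standard Gaussian measure in the remaining coordinates. Put $\|\partial F\|_\xi^2=\sum_f\|\partial_fF\|_\xi^2$, where $f$ ranges over all pairs in $V$, including $e$.

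\begin{lemma}[wall estimate]\label{lem:wall}
Let $k=|V|\le\Lambda^8+1$, let $a,w\in V$ be distinct with $w\notin e$, and let $|\xi|\le B$. Then
\[
 \E\big[|\sW_{aw}F|^2\one_{Q_{V\setminus w}}\,\big|\,\xi_e=\xi\big]
 \le\frac{CpL}{d}\Big(k\,pL\,\|F\|_\xi^2+\|\partial F\|_\xi^2\Big)+e^{-B^2/5}\|F\|_\infty^2 .
\]
\end{lemma}

\begin{proof}
We may assume $aw\in M$. The patterns of $A_{M[V]}$ cut the slice into boxes. Let $F_0$ be the function of $A_{M[V]}$ that gives the Gaussian average of $F$ over each box, and let $F_1=F-F_0$. The Gaussian measure conditioned on a box satisfies the Poincar\'e inequality with constant $1$. Therefore
\[
 \|F_0\|_\xi\le\|F\|_\xi,\qquad\|F_1\|_\xi\le\|\partial F\|_\xi .
\]

We first bound the jumps. If $g$ is Lipschitz on an interval of length $L^{-1/2}$, then its square at either endpoint is at most $2\sqrt L\int g^2+2L^{-1/2}\int(g')^2$. Apply this in the coordinate $\xi_{aw}$ on each side of $t$, where $\phi\asymp p\sqrt L$. Together with Lemma~\ref{lem:gauss}, it gives for $i=0,1$
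\begin{equation}\label{eq:trace}
 \E\big[(\sJ_{aw}F_i)^2\,\big|\,\xi_e=\xi,\ \xi_{aw}=t\big]\le\frac Cp\big(\|F_i\|_\xi^2+\|\partial_{aw}F_i\|_\xi^2\big)+Ck^2e^{-B^2/4}\|F\|_\infty^2 .
\end{equation}
The last term accounts for the complement of $Q_V$. Indeed, any other $\xi_f$ is independent of the conditioning unless $f$ forms a triangle with $e$ and $aw$. In that case it is $\xi t/\sqrt d$ plus a subgaussian variable with variance proxy at most $d/(d-1)$.

Now fix $x_{V\setminus w}$ and condition on $\xi_{aw}=t$. For a unit vector $v\perp x_a$, the variable $\ip{x_w}{v}$ is centered and subgaussian with variance proxy $1/(d-1)$. By Cauchy--Schwarz and a supremum over $v$, every $G$ satisfies
\begin{equation}\label{eq:bessel}
 |\sW_{aw}G|^2\le\frac{Cp^2L}{d}\,\E_w\big[(\sJ_{aw}G)^2\,\big|\,\xi_{aw}=t\big].
\end{equation}
We use this for $G=F_1$.

For $G=F_0$ there is an extra gain. The jump $\sJ_{aw}F_0$ depends on $x_w$ only through $y=(A_{wb})_{b\in V\setminus\{a,w\}}$. So before applying Cauchy--Schwarz, we may replace $\ip{x_w}{v}$ by its conditional mean given $y$. By subgaussianity, the conditional mean on an event of probability $\pi$ has square at most $2\log(1/\pi)/(d-1)$. The second moment of the conditional mean given $y$ is thus at most $2/(d-1)$ times the entropy of $y$. On $Q_{V\setminus w}$, Lemma~\ref{lem:gauss} for three points shows that each coordinate of $y$ equals $1$ with probability at most $2p$. Hence the entropy is at most $CkpL$, and \eqref{eq:bessel} holds for $F_0$ with an additional factor $CkpL$.

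Finally, $\xi_{aw}$ is independent of $x_{V\setminus w}$. Averaging over $x_{V\setminus w}$ and using \eqref{eq:trace} proves the lemma.
\end{proof}

\subsection{The resulting recurrence}

Define
\[
 N_k(\xi)^2=\sum_{|V|=k}\|R_V\|_\xi^2,\qquad D_k(\xi)^2=\sum_{|V|=k}\|\partial R_V\|_\xi^2,\qquad
 D_k=\operatorname*{ess\,sup}_{|\xi|\le B}\,e^{-|\xi|/\sqrt L}D_k(\xi).
\]
These vanish for $k>n$. The weight in $D_k$ is of constant order up to $\xi=t$. This is what lets us control the rare event $A_e=1$ without losing a logarithm.

\begin{proposition}[gradient recurrence]\label{prop:rec}
For $2\le k\le\Lambda^8$, we have $D_k\le Cn^{3/2}\|R\|_\infty$ and
\begin{equation}\label{eq:rec}
 D_k\le C_1k^{3/2}\sqrt\lambda\,\Big(\sqrt{pL}\,\|\sP_{\le k+1}R\|+D_{k+1}\Big)+e^{-\Lambda^8}\|R\|_\infty .
\end{equation}
\end{proposition}

\begin{proof}
We have $\nabla_aR_V=\sum_{b\in V\setminus a}(\partial_{ab}R_V)\,x_b^\perp$. On $Q_V$, the Gram matrix of the vectors $x_b^\perp$ is within $O(kB/\sqrt d)=o(1)$ of the identity. So Lemma~\ref{lem:gauss}, the identity \eqref{eq:identity}, and Cauchy--Schwarz over $w$ give, for almost every $\xi$,
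\begin{equation}\label{eq:sum}
 D_k(\xi)^2\le Cn\sum_{|V|\in\{k,k+1\}}\ \sum_{a\in V}\ \sum_{w\in V\setminus(e\cup a)}\E\big[|\sW_{aw}R_V|^2\one_{Q_{V\setminus w}}\,\big|\,\xi_e=\xi\big].
\end{equation}

Fix $a$, $w$, and the points indexed by $e\cup\{a,w\}$. As $V$ varies, the functions $\sJ_{aw}R_V$ are the Hoeffding components of $\sJ_{aw}R$ in the remaining points. Their second moments therefore sum to at most $4\|R\|_\infty^2$. With \eqref{eq:bessel} and \eqref{eq:sum}, this proves $D_k\le Cn^{3/2}\|R\|_\infty$.

Next, insert Lemma~\ref{lem:wall} in \eqref{eq:sum}. The error terms total at most $\exp(C\Lambda^9-\Lambda^{10}/5)\|R\|_\infty^2$, so
\begin{equation}\label{eq:pointwise}
 D_k(\xi)\le Ck^{3/2}\sqrt\lambda\sum_{j=k}^{k+1}\Big(\sqrt{pL}\,N_j(\xi)+D_j(\xi)\Big)+e^{-\Lambda^9}\|R\|_\infty .
\end{equation}
By Lemma~\ref{lem:gauss}, some $\xi_0\in[-1,1]$ satisfies $N_j(\xi_0)\le C\|\sP_jR\|$. Since $e\notin M$, no $R_V$ jumps in the coordinate $\xi_e$. Minkowski's inequality then gives
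\[
 N_j(\xi)\le N_j(\xi_0)+\Big|\int_{\xi_0}^\xi D_j(u)\,du\Big|\le C\|\sP_jR\|+C\sqrt L\,e^{|\xi|/\sqrt L}D_j .
\]
Substitute this in \eqref{eq:pointwise}, use $\sqrt p\,L\le C$, and take the weighted supremum. The multiple of $D_k$ on the right is absorbed because $k^{3/2}\sqrt\lambda=o(1)$. This proves \eqref{eq:rec}.
\end{proof}

\section{Closing the recursion}\label{sec:close}

Fix $2\le K\le\Lambda^2$ and $R\in\cG$. Put
\[
 \epsilon=C_1K^{3/2}\sqrt\lambda,\qquad \zeta=e^{-\Lambda^7}\|R\|_\infty,\qquad T_j=\|\sP_{\le j}R\|\ \ (j\le K),\qquad T_{K+1}=\|R\|.
\]
The coefficient in \eqref{eq:rec} is at most $1/4$ for all $k\le\Lambda^8$. Iterate \eqref{eq:rec} from level $K+1$ up to level $\lfloor\Lambda^8\rfloor$, and finish with the first bound of Proposition~\ref{prop:rec}. This gives $D_{K+1}\le\sqrt{pL}\,\|R\|+\zeta/2$. Continuing downward, we get
\begin{equation}\label{eq:Dk}
 D_k\le2\sqrt{pL}\sum_{j=k+1}^{K+1}\epsilon^{j-k}T_j+\zeta\qquad(2\le k\le K).
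\end{equation}

Let $\cA_k=\sP_k\cG_k$ be the space of top components of polynomials on $k$ vertices.

\begin{lemma}[consequences of small gradients]\label{lem:small}
For $2\le k\le K$,
\[
 \dist(\sP_kR,\cA_k)\le CD_k+\zeta,\qquad|\E[\psi_eR]|\le C\sqrt{pL}\,D_2+\zeta .
\]
\end{lemma}

\begin{proof}
Choose $\xi_0\in[-1,1]$ with $D_k(\xi_0)\le CD_k$. For $|V|=k$, let $c^V$ be the function of $A_{M[V]}$ that gives the box averages of $R_V$ on the slice $\xi_e=\xi_0$. The Poincar\'e and Minkowski inequalities give
\[
 \Big(\sum_{|V|=k}\|R_V-c^V\|_\xi^2\Big)^{1/2}\le D_k(\xi_0)+\Big|\int_{\xi_0}^\xi D_k(u)\,du\Big|\le C(1+|\xi|)e^{|\xi|/\sqrt L}D_k .
\]
Integrating the square over $\xi$ and using Lemma~\ref{lem:gauss}, we obtain $\sum_V\|R_V-c^V\|^2\le CD_k^2+\zeta^2$. The last term covers the complements of the cubes. Now $\sum_V(c^V)_V$ belongs to $\cA_k$, and $\|R_V-(c^V)_V\|\le\|R_V-c^V\|$. This proves the first bound.

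For the second, view $R_e$ as a function of $\xi_e$. Then $\E[\psi_eR]=\E[\psi_e(R_e(\xi_e)-R_e(0))]$. For $|\xi|\le B$ we have $|R_e(\xi)-R_e(0)|\le\sqrt L\,e^{|\xi|/\sqrt L}D_2$. Lemma~\ref{lem:gauss} also gives
\[
 \E\big[|\psi_e|e^{|\xi_e|/\sqrt L};\,|\xi_e|\le B\big]\le C\sqrt p+Cp^{-1/2}\big(1-\Phi(t-L^{-1/2})\big)\le C\sqrt p .
\]
The event $|\xi_e|>B$ contributes at most $\zeta$.
\end{proof}

To discard $\zeta$, we need a crude bound on the supremum of a polynomial.

\begin{lemma}[supremum bound]\label{lem:sup}
Every $f\in\cG_K$ satisfies $\|f\|_\infty\le e^{\Lambda^6}\|f\|$.
\end{lemma}

\begin{proof}
Write $f=\sum_{|V|\le K}g^V$, where $g^V$ is a combination of the monomials $\psi_S$ whose vertices, together with $e$, form exactly $V$. By Lemma~\ref{lem:gauss}, each pattern on $V$ has probability at least $e^{-\Lambda^5}$. Hence $\|g^V\|_\infty\le e^{\Lambda^5}\|g^V\|$.

Let $v\in V\setminus e$. On $Q_{V\setminus v}$, consider the conditional law of $(A_{vb})_{b\in V\setminus v}$. It agrees atom by atom with the product Bernoulli$(p)$ law, up to a factor $1+O(\Lambda^{-11})$. Under the product law, $g^V$ has mean zero. So $|\E_vg^V|\le C\Lambda^{-11}\E_v|g^V|$ on $Q_{V\setminus v}$. The complement has probability at most $K^2e^{-B^2/2}$, and therefore $\|\E_vg^V\|\le C\Lambda^{-11}\|g^V\|$. Summing over $v$ gives $\|(g^V)_V\|\ge\|g^V\|/2$.

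Since $(g^V)_V=f_V-\sum_{U\supsetneq V}(g^U)_V$, the numbers $a_k=\max_{|V|=k}\|g^V\|$ satisfy
\[
 a_k\le2\|f\|+2\sum_{j>k}n^{j-k}a_j .
\]
By downward induction, $a_k\le2(4n)^{K-k}\|f\|$. Thus $\|f\|_\infty\le2n^K(4n)^Ke^{\Lambda^5}\|f\|$.
\end{proof}

\begin{proposition}[closing the recursion]\label{prop:close}
There is an absolute constant $C_2\ge1$ such that the following holds with $\rho=2C_2\epsilon$. If $R\in\cG$ is orthogonal to $\cG_K$, then
\[
 T_k\le\rho^{K+1-k}\|R\|+2C_2K\zeta\qquad(2\le k\le K+1).
\]
\end{proposition}

\begin{proof}
Let $k\le K$ and $u\in\cA_k$. We first find a polynomial close to $u$, by a procedure analogous to Wick ordering. Start with any $\hat u\in\cG_k$ such that $\sP_k\hat u=u$. For $j=k-1,\dots,2$ in turn, subtract from $\hat u$ an element of $\cG_j$ whose top component is the projection of $\sP_j\hat u$ onto $\cA_j$. This does not change the levels above $j$. At the end, $\sP_k\hat u=u$ and $\sP_j\hat u\perp\cA_j$ for all $j<k$.

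Apply \eqref{eq:Dk} and Lemma~\ref{lem:small} to $\hat u$ in place of $R$. Lemma~\ref{lem:sup} and the bound $\epsilon\ge e^{-\Lambda}$ absorb the error term, and we get
\[
 \|\sP_j\hat u\|=\dist(\sP_j\hat u,\cA_j)\le C\epsilon\|\hat u\|\qquad(j<k).
\]
Since $K^{3/2}\epsilon=o(1)$, it follows that $\|\hat u-u\|\le C\sqrt K\epsilon\|u\|$.

Now $\E[R\hat u]=0$, and $\hat u-u$ has only levels below $k$. Hence $|\E[Ru]|\le C\sqrt K\epsilon\,T_k\|u\|$. This bounds the projection of $\sP_kR$ onto $\cA_k$. The orthogonal part is bounded by Lemma~\ref{lem:small} and \eqref{eq:Dk}. Together,
\[
 \|\sP_kR\|\le C\sqrt K\epsilon\,T_k+C\sum_{j=k+1}^{K+1}\epsilon^{j-k}T_j+C\zeta .
\]
Sum this over the levels $2,\dots,k$. The terms involving $T_j$ with $j\le k$ total at most $CK^{3/2}\epsilon T_k$, and can be absorbed. We are left with
\[
 T_k\le C_2\sum_{j=k+1}^{K+1}\epsilon^{j-k}T_j+C_2K\zeta .
\]
The claim follows by downward induction on $k$, because $C_2\sum_{i\ge1}(2C_2)^{-i}\le1$ and $C_2\sum_{i\ge1}\epsilon^i\le1/2$.
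\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:post}]
Take $C_*=2C_1C_2$ and $R=\E[F\mid A_M]-\Pi_KF$. Then $R\in\cG$ is orthogonal to $\cG_K$, and $\|R\|^2=\E[FR]$. By Lemma~\ref{lem:sup}, $\|R\|_\infty\le2e^{\Lambda^6}\|F\|_\infty$. Proposition~\ref{prop:close} gives
\[
 \|R\|^2\le\|F\|\,T_k\le\rho^{K+1-k}\|F\|\,\|R\|+e^{-2\Lambda^7/3}\|F\|_\infty^2,
\]
which implies \eqref{eq:postF}.

For $F=\psi_e$, use the second bound of Lemma~\ref{lem:small} instead. With \eqref{eq:Dk} and Proposition~\ref{prop:close}, it gives
\[
 \|R\|^2\le CpL\sum_{j=3}^{K+1}\epsilon^{j-2}T_j+C\zeta\le CpL\,\rho^{K-1}\|R\|+e^{-\Lambda^7/2}.
\]
Since $pL\rho^{K-1}\ge e^{-\Lambda^4}$, this implies \eqref{eq:poste}.
\end{proof}

\section{Triadic closure and the log-likelihood}\label{sec:cons}

\subsection{Signed cycles}

For $s\ge3$, let $\mu_s=\E\psi_S$, where $S$ is a cycle of length $s$. Put $\mu_2=1$. Estimates like the next one are well known; see~\cite{LMSY,BBa}. We include a proof of the form we need.

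\begin{lemma}[signed cycles]\label{lem:cycles}
For fixed $s\ge3$, we have $\mu_s=(1+o(1))\alpha^sd^{1-s/2}$, where
\[
 \alpha=\E[\psi_{12}\xi_{12}]=(1+o(1))\frac{\phi(\Phi^{-1}(p))}{\sqrt{p(1-p)}}\asymp\sqrt{pL}.
\]
\end{lemma}

\begin{proof}
The estimate of $\alpha$ follows from Lemma~\ref{lem:gauss} and the concavity of $\phi\circ\Phi^{-1}$. By the Funk--Hecke formula, the integral operator with kernel $\psi_{12}$ acts on spherical harmonics of degree $\ell$ as a scalar $\nu_\ell$. Here $\nu_0=0$ and $\nu_1=\alpha/\sqrt d$. The multiplicities satisfy $n_\ell\ge n_1=d$ for $\ell\ge1$, and $\mu_s=\sum_\ell n_\ell\nu_\ell^s$.

The square of the operator has kernel $\E_3[\psi_{13}\psi_{23}]$. Since $\E|\psi_{13}|\le2\sqrt p$, Lemma~\ref{lem:gauss} for three points shows that
\[
 \E_3[\psi_{13}\psi_{23}]=\alpha^2\xi_{12}/\sqrt d+O(pB^6/d)\qquad\text{when }|\xi_{12}|\le B.
\]
Integrating against $\psi_{12}$ proves the case $s=3$. The term $\alpha^2\xi_{12}/\sqrt d$ is exactly the degree-one part of the kernel. Hence $\sum_{\ell\ge2}n_\ell\nu_\ell^4\le Cp^2B^{12}/d^2=o(d\nu_1^4)$. In particular $|\nu_\ell|\le\nu_1$ for all $\ell$, and the cases $s\ge4$ follow.
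\end{proof}

\subsection{Proof of Theorem~\ref{thm:triadic}}

For $e=\{a,b\}$, let $h_e=\sum_w\psi_{aw}\psi_{bw}$, summed over the $n_e$ vertices $w$ for which $aw$ and $bw$ precede $e$. Then $\sum_en_e=\binom n3$. The space $\cG_3$ is spanned by $1$ and by those $\psi_{aw}$, $\psi_{bw}$, and $\psi_{aw}\psi_{bw}$ that involve only earlier pairs.

The edges of a forest are independent. So both $\psi_e$ and $h_e$ are orthogonal to $1$, $\psi_{aw}$, and $\psi_{bw}$. Their inner products with $\psi_{aw}\psi_{bw}$ are $\mu_3$ and $1+(n_e-1)\mu_4$, respectively. Therefore
\[
 \Pi_3\psi_e=\frac{\mu_3h_e}{1+(n_e-1)\mu_4},\qquad\|h_e\|^2=n_e\big(1+(n_e-1)\mu_4\big).
\]
By Lemma~\ref{lem:cycles}, $n\mu_4=O(\lambda)$ and $n\mu_3^2\asymp(pL)^2\lambda$. Combining this with \eqref{eq:poste} for $K=3$ gives
\[
 \sum_e\|m_e-\mu_3h_e\|^2\le Cn^2(pL)^2\lambda^2=C\Gamma_3 .
\]
The rule in the theorem is $p+\sqrt{p(1-p)}\,\mu_3h_e$, so the first assertion follows from Lemma~\ref{lem:chain}.

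For the second, note that $\kl(q_e\Vert p)=(1+O(\eta))m_e^2/2$ when $|q_e-p|\le\eta p$. By the chain rule and Proposition~\ref{prop:flat},
\[
 \KL(\RGG\Vert\PER)=\Big(\frac12+o(1)\Big)\sum_e\|m_e\|^2+O(e^{-\Lambda^6}).
\]
Also $\sum_e\|\mu_3h_e\|^2=(1+o(1))\binom n3\mu_3^2\asymp\Gamma_2$, while $\Gamma_3=o(\Gamma_2)$. The divergence is thus $(\frac12+o(1))\binom n3\mu_3^2$, and Lemma~\ref{lem:cycles} gives the stated formula.\qed

\subsection{Proof of Theorem~\ref{thm:loglik}}

Fix an order of the pairs. Put $u_e=q_e/p-1$ and $y_e=(A_e-p)/(1-p)\in[-1,1]$. Then
\[
 \log\frac{\RGG(G)}{\PER(G)}=\sum_e\log(1+u_ey_e).
\]
Both $\eta$ and $\rho$ are at most $(np/d)^{1/3}$ when $K\le\Lambda^2$. So $\eta^{J}\le n^{-13}$ for $J=39\omega$, and $\rho^{48\omega}\le n^{-16}$. Note that $\omega=o(\log n)$.

Replace each logarithm by its Taylor polynomial of degree $J$. When $|u_e|\le\eta$, the error is at most $n^{-13}$. The opposite event has probability at most $e^{-\Lambda^7}$. On it, the Taylor polynomial is at most $Jn^J$ in absolute value, and the conditional mean of $|\log(1+u_ey_e)|$ given the earlier pairs is at most $CL$. Its contribution to the $L^1$ error is therefore at most $e^{-\Lambda^6}$.

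It remains to approximate the powers $u_e^j$. Let $Z=A_e/p-1$, so that $|Z|\le n$ and $u_e=\E[Z\mid A_M]$. Let $K_j=2+48j\omega$, which is at most $\Lambda^2$ for $j\le J$. Define $g_0=1$ and $g_j=\Pi_{K_j}(Zg_{j-1})$. Then
\[
 u_e^j-g_j=u_e(u_e^{j-1}-g_{j-1})+\Big(\E[Zg_{j-1}\mid A_M]-\Pi_{K_j}(Zg_{j-1})\Big).
\]
Suppose that $\|g_{j-1}\|\le2$, so that $\|g_{j-1}\|_\infty\le2e^{\Lambda^6}$ by Lemma~\ref{lem:sup}. By Proposition~\ref{prop:flat}, the first term has norm at most $\|u_e^{j-1}-g_{j-1}\|+e^{-\Lambda^6}$. By \eqref{eq:postF} with $k=K_{j-1}$, the second has norm at most $2n^{-15}+e^{-\Lambda^6}$. By induction, $\|u_e^j-g_j\|\le3jn^{-15}$ and $\|g_j\|\le2$ for all $j\le J$.

Summing over $j$ and $e$, we obtain a polynomial in $A$ within $n^{-10}$ of the log-likelihood ratio in $L^1$. Each of its monomials involves at most $K_J\le C\omega^2$ vertices. Both $\RGG$ and the likelihood ratio are invariant under relabeling. Averaging the polynomial over all relabelings therefore does not increase the error, and it produces a linear combination of subgraph counts.\qed

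\section{The lower bound}\label{sec:lower}

We prove Theorem~\ref{thm:main}(b). In this section, constants may depend on $K$, and $r=K-1$. Fix a $K$-local law $\tP$, with polynomials $f_e$ and conditional edge probabilities $\tilde q_e$. We construct a difference operator that annihilates $f_e$, and we use cycles of length $K+1$ to show that it does not annihilate $q_e$.

\subsection{A mixed difference}

Every cycle of length $K+1$ in the complete graph has a last pair $e=\{a,b\}$ in the order, where $a<b$. The rest of the cycle is a path $a=w_0,w_1,\dots,w_{r+1}=b$. Given a partition $\cV_0,\dots,\cV_{r+1}$ of the vertices, call the cycle \emph{compatible} if $w_i\in\cV_i$ for all $i$. By considering a random partition, we can fix one with at least $cn^{r+2}$ compatible cycles.

Let $E$ be the set of pairs between $\cV_0$ and $\cV_{r+1}$. For $e\in E$, let $\mathcal P_e$ be the set of paths of compatible cycles with last pair $e$. In this section we put $h_e=\sum_{\pi\in\mathcal P_e}\psi_\pi$, which is a function of the pairs preceding $e$.

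Let $x'$ be an independent copy of the latent points. For $\theta\in\{0,1\}^r$, let $x^\theta$ use $x'$ on the blocks $\cV_i$ with $1\le i\le r$ and $\theta_i=1$, and use $x$ elsewhere. Define
\[
 \Delta F=\sum_\theta(-1)^{|\theta|}F(x^\theta),\qquad\text{so that}\qquad
 \E[\Delta F\,\Delta G]=2^r\,\E\Big[F\prod_{i=1}^r(1-\E_{\cV_i})G\Big].
\]
For $e\in E$, a monomial in $\cG_K$ involves at most $r-1$ vertices outside $e$. It misses one of the blocks $\cV_1,\dots,\cV_r$, so $\Delta$ annihilates it.

\begin{lemma}[the difference is large]\label{lem:Y}
If $p\le p_K$, then $Y=\sum_{e\in E}(\Delta m_e)^2$ satisfies $\Pbb(Y\ge c\Gamma_K)\ge c$.
\end{lemma}

\begin{proof}
Let $X=\sum_{e\in E}\Delta m_e\,\Delta h_e$ and $Z=\sum_{e\in E}(\Delta h_e)^2$, so that $X\le\sqrt{YZ}$. We claim that
\begin{equation}\label{eq:three}
 \E Y\le C\Gamma_K,\qquad\E X\ge c\sqrt{\Gamma_Kn^{r+2}},\qquad\E Z^2\le Cn^{2r+4}.
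\end{equation}
Given the claim, H\"older's inequality shows that for every $\delta>0$,
\[
 \E X\le\sqrt{\delta\Gamma_K}\,(\E Z^2)^{1/4}+(\E Y)^{1/2}(\E Z^2)^{1/4}\,\Pbb(Y\ge\delta\Gamma_K)^{1/4}.
\]
Taking $\delta$ to be a small constant proves the lemma.

The first bound in \eqref{eq:three} follows from \eqref{eq:poste}, since $\Delta m_e=\Delta(m_e-\Pi_K\psi_e)$.

For the second, use the Hoeffding decomposition based at $e$. Each path has one vertex in each block, so $\prod_{i=1}^r(1-\E_{\cV_i})h_e=\sP_{K+1}h_e$. Also $\E[m_eh_e]=\E[\psi_eh_e]=|\mathcal P_e|\mu_{K+1}$. Hence
\begin{equation}\label{eq:corr}
 2^{-r}\,\E[\Delta m_e\,\Delta h_e]=|\mathcal P_e|\mu_{K+1}-\sum_{j=2}^K\E[\sP_jm_e\,\sP_jh_e].
\end{equation}
By \eqref{eq:poste} with $K$ replaced by $\max\{j-1,2\}$, we have $\|\sP_jm_e\|\le CpL\lambda^{(j-2)/2}$.

To bound $\sP_jh_e$, let $g=K+1-j\ge1$. Suppose that $V\supseteq e$ consists of $j$ vertices of a path $\pi$. They cut $\pi$ into segments of lengths $s_i$ with $\sum_i(s_i-1)=g$. By Lemma~\ref{lem:cycles} and the independence along a forest,
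\[
 \|(\psi_\pi)_V\|^2\le\|\E[\psi_\pi\mid x_V]\|^2=\prod_i\mu_{2s_i}\le CpL\,(pL/d)^g .
\]
There are at most $n^{r-g}$ sets $V$, and each lies on at most $n^g$ paths. Thus $\|\sP_jh_e\|^2\le Cn^rpL\lambda^g$.

The sum in \eqref{eq:corr} is therefore at most $C(pL)^{3/2}(n\lambda)^{r/2}$. On the other hand, $\mu_{K+1}\ge cpL(\lambda/n)^{r/2}$ by Lemma~\ref{lem:cycles}, and $\sum_e|\mathcal P_e|\ge cn^{r+2}$. It follows that
\[
 \E X\ge\big(c-C\sqrt{pL}\big)\,n^2pL\,(n\lambda)^{r/2}.
\]
This is the second bound when $p_K$ is small enough.

For the third, expand $Z^2$ into terms $\prod_{i=1}^4\Delta\psi_{\pi_i}$, where $\pi_1,\pi_2$ have the same endpoints and so do $\pi_3,\pi_4$. Suppose an internal vertex $w$ lies on exactly one of the four paths. Then exchanging $x_w$ and $x_w'$ reverses the sign of the term, so its mean is zero. In every other term, each of the $r+2$ blocks contains either two vertices used twice each, or a single vertex used four times.

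There are at most $Cn^{2r+4-j}$ terms with $j$ blocks of the latter kind. A pair used more than twice must join two consecutive such blocks, so there are at most $j$ such pairs. Now expand the differences and apply Lemma~\ref{lem:gauss} to the boundedly many points involved. We have $\E|\psi_f|^i\le1$ for $i\le2$, and $\E|\psi_f|^i\le C/p$ for $i\le4$. So each term has mean at most $Cp^{-j}$ in absolute value. Since $np\ge1$, the third bound follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(b)}

Let
\[
 \cH_e=1-\sqrt{q_e\tilde q_e}-\sqrt{(1-q_e)(1-\tilde q_e)},\qquad \cH=\sum_e\cH_e .
\]
Let $[f_e]$ denote $f_e$ truncated to $[p/2,3p/2]$. If $|q_e-p|\le p/4$, then $[f_e]$ lies between $q_e$ and $\tilde q_e$, and so $\cH_e\ge c(q_e-[f_e])^2/p$.

By Proposition~\ref{prop:flat}, with probability $1-o(1)$ we have $|q_e(x^\theta)-p|\le p/4$ for all $e$ and $\theta$. On this event, every $e\in E$ satisfies
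\[
 |\Delta q_e|\le2^r\sum_\theta\big|q_e(x^\theta)-[f_e](x^\theta)\big| .
\]
Indeed, if none of the values $f_e(x^\theta)$ is truncated, this holds because $\Delta f_e=0$. Otherwise, some term of the sum is at least $p/4$, while $|\Delta q_e|\le2^rp/4$. Thus $Y\le C\sum_\theta\cH(x^\theta)$ on this event. Each $x^\theta$ has the law of $x$, so Lemma~\ref{lem:Y} yields
\begin{equation}\label{eq:H}
 \Pbb(\cH\ge c\Gamma_K)\ge c .
\end{equation}
Since $\kl(q_e\Vert\tilde q_e)\ge2\cH_e$, the bound on the KL divergence follows from the chain rule.

For total variation we use the standard Hellinger supermartingale. Let $\mathcal L=\tP(G)/\RGG(G)$ with $G\sim\RGG$. Conditioning on the pairs one at a time gives $\E[\sqrt{\mathcal L}\,e^{\cH}]\le1$. Put $\ell=\min\{\mathcal L,1\}$ and $h=\min\{\cH,1\}$. Then $\E[\ell(1+h)]\le1$ and $\E\ell=1-\TV(\RGG,\tP)$. Hence
\[
 \E h\le\E[\ell h]+\E[1-\ell]\le2\TV(\RGG,\tP).
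\]
Now \eqref{eq:H} completes the proof.\qed

\section{Concentration of the conditional edge probabilities}\label{sec:flat}

The argument below is a variant of the transport argument of~\cite{LMSY} for intersections of spherical caps.

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
Let $e=\{1,2\}$, and let $\sigma$ be the uniform measure on the sphere. Let $S$ be the set of points that have the same adjacencies as $x_1$ to all $x_w$ with $1w\in M$. Given $A_M$ and $x_2,\dots,x_n$, the point $x_1$ has law $\sigma_S=\sigma(\cdot\mid S)$. So $q_e$ is a conditional expectation of
\[
 q'=\sigma_S\{z:\sqrt d\,\ip z{x_2}\ge t\}.
\]
Since $e\notin M$, the set $S$ is independent of $x_2$.

By Bernstein's inequality, vertex $1$ has at most $2np+\Lambda^9$ neighbors, except with probability $e^{-c\Lambda^9}$. There are at most $\exp(2np\Lambda+\Lambda^{10})$ adjacency patterns with that few neighbors. Given $x_3,\dots,x_n$, the probability of a pattern is the measure of its set $S$. Hence $\sigma(S)\ge e^{-b}$ for $b=4np\Lambda^{10}$, except with probability at most $\delta=e^{-\Lambda^8}$.

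Fix such a set $S$, and let $\varrho=C\sqrt{b/d}$. If a set $T$ has $\sigma_S(T)>\delta$, then $\sigma(T)\ge e^{-2b}$. By concentration on the sphere, its $\varrho$-neighborhood $T^\varrho$ then has measure at least $1-\delta$. So $\sigma_S(T)\le\sigma(T^\varrho)+\delta$ for all $T$. By Strassen's theorem~\cite{Strassen}, there is a coupling of $z\sim\sigma_S$ and $z'\sim\sigma$ with $\Pbb(|z-z'|>\varrho)\le\delta$.

Take this coupling independent of $x_2$. Then $\sqrt d\,|\ip{z-z'}{x_2}|\le\varrho B$, except with probability at most $2\delta$. It follows that
\[
 |q'-p|\le\Pbb(|\xi_{12}-t|\le\varrho B)+\beta(x_2)
\]
for some $\beta\ge0$ with $\E\beta(x_2)\le2\delta$. Since $\varrho B\le C\Lambda^{10}\sqrt{np/d}\le L^{-1/2}$, Lemma~\ref{lem:gauss} bounds the first term by $Cp\sqrt L\,\varrho B\le\eta p/2$.

Averaging over $S$ gives $\E(|q'-p|-\eta p/2)_+\le3\delta$. By convexity, the same bound holds for $q_e$. Markov's inequality now gives $\Pbb(|q_e-p|>\eta p)\le6\delta/(\eta p)\le e^{-\Lambda^7}$.
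\end{proof}

\begin{thebibliography}{DMSWX26b}

\bibitem[BB24]{BBa} K.~Bangachev and G.~Bresler. On the Fourier coefficients of high-dimensional random geometric graphs. \emph{STOC}, 2024.

\bibitem[BB25]{BBb} K.~Bangachev and G.~Bresler. Sandwiching random geometric graphs and Erd\H{o}s--R\'enyi with applications: sharp thresholds, robust testing, and enumeration. \emph{STOC}, 2025.

\bibitem[BBN20]{BBN} M.~Brennan, G.~Bresler, and D.~Nagaraj. Phase transitions for detecting latent geometry in random graphs. \emph{Probab. Theory Related Fields} 178, 2020.

\bibitem[BDER16]{BDER} S.~Bubeck, J.~Ding, R.~Eldan, and M.~Z.~R\'acz. Testing for high-dimensional geometry in random graphs. \emph{Random Structures Algorithms} 49, 2016.

\bibitem[CW19]{CW} D.~Ch\'etelat and M.~T.~Wells. The middle-scale asymptotics of Wishart matrices. \emph{Ann. Statist.} 47, 2019.

\bibitem[DGLU11]{DGLU} L.~Devroye, A.~Gy\"orgy, G.~Lugosi, and F.~Udina. High-dimensional random geometric graphs and their clique number. \emph{Electron. J. Probab.} 16, 2011.

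\bibitem[DMSWX26a]{DMSWXa} H.~Du, C.~Mao, N.~Sun, Y.~Wu, and J.~Xu. Resolution of the detection threshold conjecture for random geometric graphs in the $d>n$ regime. arXiv:2607.02013, 2026.

\bibitem[DMSWX26b]{DMSWXb} H.~Du, C.~Mao, N.~Sun, Y.~Wu, and J.~Xu. Sharp detection thresholds for random geometric graphs with polynomial average degrees. arXiv:2610.08517, 2026.

\bibitem[FZ26]{FZ} M.~Fernandez~V and Y.~Zhu. Spectral concentration and recovery in sparse high-dimensional random geometric graphs. arXiv:2607.14304, 2026.

\bibitem[HMS26]{HMS} Z.~Hunter, A.~Milojevi\'c, and B.~Sudakov. Distinguishability threshold for random geometric graphs. arXiv:2607.22480, 2026.

\bibitem[Hoe48]{Hoeffding} W.~Hoeffding. A class of statistics with asymptotically normal distribution. \emph{Ann. Math. Statist.} 19, 1948.

\bibitem[LMSY22]{LMSY} S.~Liu, S.~Mohanty, T.~Schramm, and E.~Yang. Testing thresholds for high-dimensional sparse random geometric graphs. \emph{STOC}, 2022.

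\bibitem[Mui82]{Muirhead} R.~J.~Muirhead. \emph{Aspects of Multivariate Statistical Theory}. Wiley, 1982.

\bibitem[MW26]{MW} C.~Mao and T.~L.~H.~Wee. Optimal detection of geometry in random graphs and kernel matrices at critical thresholds. arXiv:2610.15272, 2026.

\bibitem[MWX26]{MWX} C.~Mao, Y.~Wu, and J.~Xu. Random geometric graphs with smooth kernels: sharp detection threshold and a spectral conjecture. arXiv:2602.14998, 2026.

\bibitem[MZ24]{MZ} C.~Mao and S.~Zhang. Impossibility of latent inner product recovery via rate distortion. \emph{Allerton Conference}, 2024.

\bibitem[Str65]{Strassen} V.~Strassen. The existence of probability measures with given marginals. \emph{Ann. Math. Statist.} 36, 1965.

\end{thebibliography}

\end{document}
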